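# A PROBABILISTIC APPROACH TO VECTOR BALANCING IN CONVEX BODIES

Claude

*Autonomous unpublished manuscript*

We prove a vector balancing theorem for every isotropic log-concave measure $\mu$ and every convex set $K$ of positive measure: all but $C\log(1/\mu(K))$ members of any family of unit vectors can be given signs, and the others fractional coefficients, so that the sum lies in a fixed dilate of $K$, suitably centered. Up to the values of the constants, this contains the Komlós conjecture, Banaszczyk's theorem and the partial coloring lemma. It follows that the Komlós bound holds in every symmetric isotropic convex body, and that the balancing constant of any symmetric body lies between the two sides of Bourgain's slicing inequality. The proof uses the recent solution of the Kannan–Lovász–Simonovits conjecture to build a smooth density on an arbitrary convex body out of independent random vectors.

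**1. Introduction.** We write $|\cdot|$ for the Euclidean norm on $\mathbb R^n$ and $B_p^n$ for the unit ball of $\ell_p^n$. A random vector is *isotropic* if it is centered and has identity covariance. Given symmetric convex bodies $U,K\subset\mathbb R^n$, let $\beta(U,K)$ be the least $r$ such that every finite family $v_1,\dots,v_m\in U$ admits signs $\varepsilon_i\in\{-1,1\}$ with $\sum\varepsilon_iv_i\in rK$. The letter $C$ denotes absolute constants.

Two classical results bound signed sums of unit vectors by means of the standard Gaussian measure $\gamma_n$. Banaszczyk's theorem [4] gives $\beta(B_2^n,K)\le 5$ when $\gamma_n(K)\ge1/2$. The partial coloring lemma [14, 15, 20, 22, 23] requires only $\gamma_n(K)\ge e^{-cn}$, but leaves a fixed proportion of $n$ vectors unsigned. Barthe, Guédon, Mendelson and Naor [6] combined Banaszczyk's theorem with their Gaussian estimates for sections of $B_p^n$. For vectors spanning $d$ dimensions they obtained the bounds $C\sqrt{\log d}$ in $\ell_\infty$ and $C\sqrt p\,d^{1/p}$ in $\ell_p$.

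Their motivation was the Komlós conjecture, $\beta(B_2^n,B_\infty^n)\le C$. After the progress of Bansal and Jiang [5], it was proved by Guo, Fang and Lu [16], and a short proof was given by Karingula and Lovett [17]. These arguments apply to any symmetric convex body which supports a probability density of small variation in every direction. On the cube such a density can be written down explicitly.

Our main result shows that the Gaussian measure and the uniform measure on the cube can be replaced by any isotropic log-concave measure. It also covers the whole range between sets of constant measure and sets of exponentially small measure.

THEOREM 1. *Let $\mu$ be an isotropic log-concave probability measure on $\mathbb R^n$, let $K$ be a closed convex set with $\mu(K)>0$, and set $b=\mu(K)^{-1}\int_Kx\,d\mu$. For every $v_1,\dots,v_m\in B_2^n$ and $a\in[0,1]^m$ there is $x\in[0,1]^m$ such that*

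$$\sum_{i=1}^m(x_i-a_i)v_i\in C(K-b)\qquad\text{and}\qquad \#\{i;\ x_i\notin\{0,1\}\}\le C\log\frac1{\mu(K)}.$$

*If $\mu(K)\ge1/2$, one can take $x\in\{0,1\}^m$.*

Signs correspond to $a_i=1/2$, and $b=0$ when $\mu$ and $K$ are symmetric. The number of fractional coordinates is optimal up to the constant. To our knowledge the theorem is new even for $\mu=\gamma_n$ in the range $1\ll\log(1/\gamma_n(K))\ll n$, where repeated partial coloring requires an unbounded dilation of $K$.

For the uniform density on $K$, the directional variation used in [16, 17] is twice the volume of a hyperplane *projection* of $K$, divided by $\mathrm{vol}(K)$. We show that hyperplane *sections* suffice. These can be smaller by a factor of order $\sqrt n$, as they are for the cube [2].

THEOREM 2. *For every symmetric convex body $K\subset\mathbb R^n$,*

$$\frac1{\mathrm{vol}(K)^{1/n}}\le\beta(B_2^n,K)\le C\max_{\theta\in S^{n-1}}\frac{\mathrm{vol}_{n-1}(K\cap\theta^\perp)}{\mathrm{vol}(K)}.$$

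*If the uniform measure on $K$ has a scalar covariance matrix, then $\beta(B_2^n,K)\le C\,\mathrm{vol}(K)^{-1/n}$.*

The left inequality is classical [3, 19]. The comparison of the two outer terms is Bourgain's slicing inequality, so the right inequality implies both that inequality and the Komlós conjecture.

In arbitrary position, the hereditary form of the volume lower bound determines $\beta(U,K)$ up to a factor $C\log n$ [13]. After a suitable linear map, the volume bound itself is sharp up to a constant, for every pair of bodies.

COROLLARY 1. *Let $U,K\subset\mathbb R^n$ be symmetric convex bodies, and let $\Delta(U)=\max_{u_i\in U}|\det(u_1,\dots,u_n)|^{1/n}$. Then*

$$\frac{\Delta(U)}{\mathrm{vol}(K)^{1/n}}\le\inf_{T\in SL_n}\beta(TU,K)\le C\,\frac{\Delta(U)}{\mathrm{vol}(K)^{1/n}}.$$

We rely on two deep facts. There are absolute constants $\kappa,L$ such that every isotropic log-concave vector $X$ in $\mathbb R^n$, with density $\rho_X$, satisfies

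$$\mathrm{Var}\,f(X)\le\kappa\,\mathbb E|\nabla f(X)|^2\quad\text{for all Lipschitz } f\in C^1(\mathbb R^n), \tag{1}$$

$$\|\rho_X\|_\infty\le L^n. \tag{2}$$

Inequality (1) is the Kannan–Lovász–Simonovits conjecture, established in the recent preprints of Bizeul, Klartag and Lehec [8], Song and Zhang [25], and Balasubramanian and Kasiviswanathan [1]. Inequality (2) is the slicing theorem of Klartag and Lehec [18].

The approach of [6] is to realize measures on $B_p^n$ through independent random variables. In Section 2 we realize a smooth measure on an arbitrary convex body in a similar spirit, as a convex combination of independent random points.

THEOREM 3. *Let $X_1,X_2,\dots$ be independent copies of an isotropic random vector $X$ satisfying (1). Put $q=1-1/(3\kappa)$ and*

$$S=(1-q)\sum_{j\ge1}q^{j-1}X_j .$$

*Then $S$ has a density $\rho\in W^{1,1}(\mathbb R^n)$, and for every $v\in\mathbb R^n$,*

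$$\Big(\int|\partial_v\rho|\Big)^2\le\int\frac{(\partial_v\rho)^2}{\rho}\le27\kappa|v|^2 .$$

The weights add up to one, so $S$ lies in every closed convex set which contains $X$. Section 2.1 proves a converse: up to a constant, the least directional variation of a density on a convex body is determined by the covariances of the log-concave measures which it supports.

In Section 3.1 we combine Theorem 3 with the argument of [17] to compare signed sums with log-concave vectors in the convex order. For Gaussian vectors this is a distributional form of Banaszczyk's theorem (compare [12]).

THEOREM 4. *Let $X$ be a centered log-concave vector with invertible covariance $\Sigma$, and let $\langle\Sigma^{-1}v_i,v_i\rangle\le1$ for $1\le i\le m$. Put $C_0=47\sqrt\kappa$. There are random signs $\varepsilon_1,\dots,\varepsilon_m$ such that for every convex $f:\mathbb R^n\to\mathbb R$,*

$$\mathbb Ef\Big(\sum_{i=1}^m\varepsilon_iv_i\Big)\le\mathbb Ef(C_0X).$$

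*In particular, if $X$ takes its values in a closed convex set $D$, then $\sum\varepsilon_iv_i\in C_0D$ almost surely.*

Section 3.2 treats sets of small measure and proves Theorem 1. Section 3.3 contains the proofs of Theorem 2 and Corollary 1, and Section 3.4 gives two concrete cases. We give no efficient algorithm, and we do not determine $\beta(B_2^n,K)$ up to a constant for bodies in arbitrary position.

**2. Representation of smooth measures on convex bodies.** We start with the construction of a Stein kernel from a Poincaré inequality, due to Courtade, Fathi and Pananjady [11]. Note that linear functions in (1) give $\kappa\ge1$.

LEMMA 2 ([11]). *Let $X$ be isotropic and satisfy (1). There is a measurable map $\tau$ from $\mathbb R^n$ to the $n\times n$ matrices such that for every $u\in\mathbb R^n$ and every Lipschitz $f\in C^1(\mathbb R^n)$,*

$$\mathbb E\langle\tau(X)u,\nabla f(X)\rangle=\mathbb E\,\langle X,u\rangle f(X),\qquad \mathbb E\tau(X)=I,\qquad\mathbb E|\tau(X)u|^2\le\kappa|u|^2 .$$

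PROOF. Let $H$ be the closure of the gradients of such functions in the space of vector fields which are square integrable for the law of $X$. Since $X$ is isotropic, (1) gives

$$|\mathbb E\,\langle X,u\rangle f(X)|\le|u|\,(\mathrm{Var}f(X))^{1/2}\le\sqrt\kappa\,|u|\,\|\nabla f\|_H .$$

Hence the functional $\nabla f\mapsto\mathbb E\langle X,u\rangle f(X)$ is represented by an element of $H$ of norm at most $\sqrt\kappa|u|$. This element is linear in $u$, and we call it $\tau(\cdot)u$. Taking $f$ linear yields $\mathbb E\tau(X)=I$. □

The lemma allows integration by parts along the random direction $\tau(X)v$, which equals $v$ only on average. We use the next independent copy to correct the error, and continue in this way.

PROOF OF THEOREM 3. Write $S=\sum c_jX_j$, where $c_j=q^{j-1}/(3\kappa)$. The series converges absolutely, almost surely. Define

$$r_0=v,\qquad r_j=r_{j-1}-\frac1\kappa\,\tau(X_j)r_{j-1}.$$

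The vector $r_{j-1}$ is a function of $X_1,\dots,X_{j-1}$. Conditioning on these variables and using Lemma 2,

$$\mathbb E|r_j|^2\le\Big(1-\frac2\kappa+\frac1\kappa\Big)\mathbb E|r_{j-1}|^2\le q^3\,\mathbb E|r_{j-1}|^2 .$$

Thus $\mathbb E|r_j|^2\le q^{3j}|v|^2$.

Let $f$ be smooth and compactly supported. Condition on $(X_i)_{i\ne j}$ and apply Lemma 2 to the function $x\mapsto f(c_jx+\sum_{i\ne j}c_iX_i)$. This gives

$$\mathbb E\langle r_{j-1}-r_j,\nabla f(S)\rangle=\frac1{\kappa c_j}\,\mathbb E\,\langle X_j,r_{j-1}\rangle f(S). \tag{3}$$

The variables $\langle X_j,r_{j-1}\rangle$ are martingale differences with variances $\mathbb E|r_{j-1}|^2$. Therefore the series $\xi=\sum_j(\kappa c_j)^{-1}\langle X_j,r_{j-1}\rangle$ converges in $L_2$, and

$$\mathbb E\xi^2\le\sum_{j\ge1}9q^{-2(j-1)}q^{3(j-1)}|v|^2=27\kappa|v|^2 .$$

Summing (3) over $j$, we obtain $\mathbb E\,\partial_vf(S)=\mathbb E\,\xi f(S)$.

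In particular, the distributional gradient of the law of $S$ is a finite measure, so this law has a density $\rho$ of bounded variation. The same identity then reads $\partial_v\rho(x)=-\mathbb E[\xi\mid S=x]\,\rho(x)$. Both inequalities follow from Jensen's inequality. □

2.1. *An application: the least directional variation of a density.* This subsection is not used later. Its purpose is to show that Theorem 4 contains, up to a constant, every bound obtainable from the criterion of [16, 17].

Let $K$ be a convex body and $U$ a compact set spanning $\mathbb R^n$. Define

$$t(U,K)=\inf_\rho\max_{v\in U}\int|\partial_v\rho|,\qquad s(U,K)=\inf_\Sigma\max_{v\in U}\langle\Sigma^{-1}v,v\rangle^{1/2}.$$

Here $\rho$ runs over the probability densities in $W^{1,1}(\mathbb R^n)$ vanishing outside $K$, and $\Sigma$ runs over the covariance matrices of log-concave densities supported in $K$.

PROPOSITION 3. *One has $(27\kappa)^{-1/2}\,t(U,K)\le s(U,K)\le4\,t(U,K)$.*

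The proof passes through the first Dirichlet eigenfunction. Its relation to hyperplane projections is studied by Naor [21], and its use in balancing problems, through the Fisher information, appears in the work of Smirnov and Vershynin [24].

PROOF. The left inequality is Theorem 3 after an affine change of variables.

For the right one, let $\int|\partial_v\rho|\le t$ for all $v\in U$, and let $Y_1,Y_2,Y_3$ be independent with density $\rho$. Bobkov, Chistyakov and Götze [9] proved that a sum of three independent real random variables, whose densities have total variations $t_1,t_2,t_3$, has Fisher information at most $(t_1t_2+t_1t_3+t_2t_3)/2$. Apply this conditionally on the projections of the $Y_j$ onto $v^\perp$. By independence and the convexity of the Fisher information, the density $\psi^2$ of $(Y_1+Y_2+Y_3)/3$ satisfies

$$4\int(\partial_v\psi)^2\le\frac{27}2\Big(\int|\partial_v\rho|\Big)^2\qquad(v\in\mathbb R^n).$$

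Hence $\psi\in H_0^1(\mathrm{int}\,K)$, and $\int(\partial_v\psi)^2\le4t^2$ for $v\in U$.

For a positive definite matrix $A$, let $\lambda(A)$ be the first Dirichlet eigenvalue of $-\mathrm{div}(A\nabla)$ on $K$. Fix $\eta>0$, and let $A_0$ maximize $\lambda$ on the compact convex set $\eta I+\mathrm{conv}\{v\otimes v;\ v\in U\}$. Testing with $\psi$ gives $\lambda(A_0)\le4t^2+\eta\int|\nabla\psi|^2$.

Let $\varphi$ be the positive eigenfunction for $A_0$ with $\int\varphi^2=1$. It is log-concave by the theorem of Brascamp and Lieb [10]. Since the eigenvalue is simple, the derivative of $\lambda$ at $A_0$ in the direction $B$ is $\int\langle B\nabla\varphi,\nabla\varphi\rangle$. For $B=\eta I+v\otimes v-A_0$ with $v\in U$ this derivative is nonpositive, so $\int(\partial_v\varphi)^2\le\lambda(A_0)$.

Let $z$ and $\Sigma$ be the mean and covariance of the density $\varphi^2$. For every $\theta\in\mathbb R^n$ and $v\in U$,

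$$\langle v,\theta\rangle=-2\int\langle x-z,\theta\rangle\,\varphi\,\partial_v\varphi\le2\,\langle\Sigma\theta,\theta\rangle^{1/2}\lambda(A_0)^{1/2}.$$

Take $\theta=\Sigma^{-1}v$ and let $\eta\to0$. □

**3. Balancing vectors in convex sets.**

3.1. *Bounds via the convex order.* The induction in the next lemma, which splits two translates of a density into their maximum and their minimum, is that of Karingula and Lovett [17]. We carry convex functions through it.

LEMMA 4. *Let $(\rho_\omega)$ be a finite family of nonnegative integrable functions on $\mathbb R^n$ with finite first moments, whose masses $p_\omega=\int\rho_\omega$ add up to one. Assume that*

$$\sum_\omega\|\rho_\omega(\cdot+6v_i)-\rho_\omega\|_{L_1}\le\frac23\qquad(1\le i\le m). \tag{4}$$

*Then for any convex Lipschitz functions $f_\omega$ there are signs $\varepsilon_i$ and points $x_\omega$ such that*

$$\sum_\omega p_\omega x_\omega=\sum_\omega\int x\rho_\omega(x)\,dx+\sum_{i=1}^m\varepsilon_iv_i\qquad\text{and}\qquad\sum_\omega p_\omega f_\omega(x_\omega)\le\sum_\omega\int f_\omega\rho_\omega .$$

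PROOF. Indices with $p_\omega=0$ play no role. For $m=0$, take for $x_\omega$ the barycenter of $\rho_\omega$ and apply Jensen's inequality.

For $m\ge1$, set $h=3v_m$ and

$$\rho_{\omega0}(x)=\tfrac12\max\{\rho_\omega(x+h),\rho_\omega(x-h)\},\qquad f_{\omega0}(x)=\min_{|t|\le1}f_\omega(x+th),$$

$$\rho_{\omega1}(x)=\tfrac12\min\{\rho_\omega(x+h),\rho_\omega(x-h)\},\qquad f_{\omega1}(x)=\max_{|t|\le1}f_\omega(x+th).$$

The functions $f_{\omega0},f_{\omega1}$ are convex and Lipschitz. The sum $\rho_{\omega0}+\rho_{\omega1}$ has the same mass and first moment as $\rho_\omega$. The new family satisfies (4) for $i<m$, because

$$|\max(a,b)-\max(a',b')|+|\min(a,b)-\min(a',b')|\le|a-a'|+|b-b'| .$$

Next, $f_{\omega0}(x)$ is at most the smaller of the two numbers $f_\omega(x\pm h)$, and $f_{\omega1}(x)$ equals the larger. The rearrangement inequality therefore gives

$$(f_{\omega0}\rho_{\omega0}+f_{\omega1}\rho_{\omega1})(x)\le\tfrac12\big[(f_\omega\rho_\omega)(x+h)+(f_\omega\rho_\omega)(x-h)\big]. \tag{5}$$

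Finally, (4) for $i=m$ shows that $s:=\sum_\omega p_{\omega1}\ge\frac12(1-\frac13)=\frac13$.

The induction hypothesis for the new family provides signs $\varepsilon_1,\dots,\varepsilon_{m-1}$ and points $x_{\omega0},x_{\omega1}$. Choose $t_\omega\in[-1,1]$ with $f_{\omega0}(x_{\omega0})=f_\omega(x_{\omega0}+t_\omega h)$, and put $r=\sum p_{\omega0}t_\omega$. Since $|r|\le1-s\le2/3$, there is a sign $\varepsilon_m$ with $|\varepsilon_m/3-r|\le1/3\le s$. Thus $r+st=\varepsilon_m/3$ for some $t\in[-1,1]$. Define $x_\omega$ by

$$p_\omega x_\omega=p_{\omega0}(x_{\omega0}+t_\omega h)+p_{\omega1}(x_{\omega1}+th).$$

The shifts add up to $(r+st)h=\varepsilon_mv_m$, which proves the required identity. By convexity,

$$p_\omega f_\omega(x_\omega)\le p_{\omega0}f_{\omega0}(x_{\omega0})+p_{\omega1}f_{\omega1}(x_{\omega1}).$$

Summing over $\omega$ and using the induction hypothesis and (5) proves the inequality. □

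PROOF OF THEOREM 4. After a linear map we may assume that $\Sigma=I$. Let $S$ be given by Theorem 3, and let $\rho$ be the density of $C_0S$. Then

$$\|\rho(\cdot+6v_i)-\rho\|_{L_1}\le6\int|\partial_{v_i}\rho|\le\frac{6\sqrt{27\kappa}}{C_0}\le\frac23 .$$

Apply Lemma 4 to the single function $\rho$. For every convex Lipschitz $f$ it gives signs with

$$f\Big(\sum\varepsilon_iv_i\Big)\le\mathbb Ef(C_0S)\le\mathbb Ef(C_0X).$$

The last step holds because $S$ is a convex combination of copies of $X$.

Consequently, as $f$ varies, the vectors $\big(f(\sum\varepsilon_iv_i)-\mathbb Ef(C_0X)\big)_{\varepsilon\in\{-1,1\}^m}$ form a convex cone which misses the open positive orthant. A separating functional, once normalized, is a probability distribution on $\{-1,1\}^m$ for which the theorem holds for all convex Lipschitz $f$. Monotone convergence gives the general case. For the last assertion, take $f$ to be the distance to $C_0D$. □

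REMARK. Log-concavity cannot be replaced by a $\psi_2$ condition on linear functionals. Index the coordinates of $\mathbb R^n$, $n=2^d-1$, by the sign sequences of length less than $d$. For a sign sequence $s$ of length $k\le d$, put

$$W_s(x)=\sum_{j=1}^ks_jx_{(s_1,\dots,s_{j-1})},\qquad\|x\|=\max_s|W_s(x)| .$$

Every $\varepsilon\in\{-1,1\}^n$ has norm $d$, as one sees by choosing $s_j=\varepsilon_{(s_1,\dots,s_{j-1})}$.

Now let $\eta$ be uniform on $\{-1,1\}^n$. Set $X_u=\eta_u$ if $|W_s(\eta)|\le2\sqrt d$ for every initial segment $s$ of $u$, including $u$ itself, and $X_u=0$ otherwise. Ordered by length, the $X_u$ are martingale differences bounded by one, so $\mathbb Ee^{\langle\theta,X\rangle}\le e^{|\theta|^2/2}$. The covariance of $X$ is diagonal, with entries at least $3/4$ by Kolmogorov's maximal inequality. Yet $\|X\|\le3\sqrt d$.

3.2. *Sets of small measure.* Conditioning on a convex set may shrink the covariance, but only in few directions. The next lemma records this at all scales. Put $c_0=1/(8\pi eL^2)$, with $L$ as in (2).

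LEMMA 5. *Let $\mu$ and $K$ be as in Theorem 1. Let $k_l$ be the number of eigenvalues smaller than $c_02^{-l}$ of the covariance matrix of $\mu(\cdot\mid K)$. Then $\sum_{l\ge1}k_l\le3\log(1/\mu(K))$. If $\mu(K)\ge1/2$, all the $k_l$ vanish.*

PROOF. Let $\lambda_1,\dots,\lambda_k$ be the eigenvalues smaller than $c_0$, and let $E$ be the span of the corresponding eigenvectors. We may assume that $k\ge1$. The marginal of $\mu$ on $E$ is isotropic and log-concave. By (2), the marginal of $\mu(\cdot\mid K)$ on $E$ has density at most $L^k/\mu(K)$, so its differential entropy is at least $\log\mu(K)-k\log L$.

This entropy is also at most $\frac12\sum_i\log(2\pi e\lambda_i)$, the entropy of a Gaussian vector with the same covariance. Hence

$$\sum_{i=1}^k\log\frac{4c_0}{\lambda_i}\le2\log\frac1{\mu(K)} .$$

Each term exceeds $\log4$, which forces $\mu(K)<1/2$. The first assertion follows from $\sum_{l\ge1}k_l\le\sum_i\log_2(c_0/\lambda_i)$. □

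We shall restore the lost variance by setting aside a few of the vectors. They are chosen by maximizing a determinant, as in the construction of volumetric spanners [7]. The point of the next lemma is that their number depends only on the number of small eigenvalues.

LEMMA 6. *Let $\Sigma$ be positive definite, with at most $k$ eigenvalues smaller than one. Let $v_1,\dots,v_m\in B_2^n$ and $0<\delta\le1/4$. There is $J\subset\{1,\dots,m\}$ with $\#J\le k/\delta$ such that $M=\Sigma+\delta\sum_{j\in J}v_j\otimes v_j$ satisfies $\langle M^{-1}v_i,v_i\rangle\le4$ for all $i\notin J$.*

PROOF. Choose $J$ to maximize

$$(1+4\delta)^{-\#J}\det\Big(\Sigma+\delta\sum_{j\in J}v_j\otimes v_j\Big).$$

Adding an index $i\notin J$ multiplies the determinant by $1+\delta\langle M^{-1}v_i,v_i\rangle$. Hence $\langle M^{-1}v_i,v_i\rangle\le4$.

Removing an index $j\in J$ multiplies it by $1-\delta\langle M^{-1}v_j,v_j\rangle$. Hence $\delta\langle M^{-1}v_j,v_j\rangle\ge4\delta/(1+4\delta)\ge2\delta$. Writing $N=M-\Sigma$ and summing over $j\in J$,

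$$2\delta\,\#J\le\mathrm{Tr}(M^{-1}N)=\sum_i\frac{\alpha_i}{1+\alpha_i},$$

where $\alpha_1\ge\alpha_2\ge\cdots$ are the eigenvalues of $N^{1/2}\Sigma^{-1}N^{1/2}$.

By assumption, $\Sigma^{-1}\le I+R$ for a positive semidefinite $R$ of rank at most $k$. Thus $N^{1/2}\Sigma^{-1}N^{1/2}\le N+N^{1/2}RN^{1/2}$. By Weyl's inequality, $\alpha_{k+i}$ is at most the $i$th largest eigenvalue of $N$. It follows that

$$2\delta\,\#J\le k+\mathrm{Tr}\,N\le k+\delta\,\#J. \qquad\square$$

PROPOSITION 7. *Let $Y$ be a centered log-concave vector with values in a closed convex set $D$. Assume that its covariance $\Sigma$ is invertible and has at most $k$ eigenvalues smaller than $\sigma^2$, where $\sigma>0$. Then for every $v_1,\dots,v_m\in B_2^n$ there is $y\in[-1,1]^m$ such that*

$$\sum_{i=1}^my_iv_i\in\frac{2C_0}\sigma D\qquad\text{and}\qquad\#\{i;\ |y_i|<1\}\le12C_0^2k .$$

PROOF. Replacing $Y$ and $D$ by $Y/\sigma$ and $D/\sigma$, we may assume that $\sigma=1$. Let $J$ and $M$ be given by Lemma 6 with $\delta=1/(12C_0^2)$. Let $(\zeta_j)_{j\in J}$ be uniform on $[-1,1]$, independent of each other and of $Y$. The vector

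$$Z=Y+\frac1{2C_0}\sum_{j\in J}\zeta_jv_j$$

is centered and log-concave, and its covariance is $M$. Theorem 4 applies to $Z$ and the vectors $v_i/2$, $i\notin J$. It gives signs $(y_i)_{i\notin J}$ with

$$\sum_{i\notin J}y_iv_i\in2C_0D+\sum_{j\in J}[-v_j,v_j],$$

since the set on the right is closed and convex. Moving the contribution of the segments to the left defines $y_j\in[-1,1]$ for $j\in J$. □

We now round binary digits one at a time, following Lovász, Spencer and Vesztergombi [19]. Finer digits tolerate a smaller value of $\sigma$, and this keeps the total number of exceptions bounded.

PROOF OF THEOREM 1. Let $Y+b$ have law $\mu(\cdot\mid K)$, and put $D=K-b$. Then $Y$ is centered and log-concave, its covariance is invertible, and $0\in D$.

Suppose first that the coordinates of $a$ are multiples of $2^{-N}$. Start from $x=a$, with all indices declared active. We perform steps $l=N,N-1,\dots,1$. Before step $l$, every active coordinate will be a multiple of $2^{-l}$.

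At step $l$, let $I_l$ be the set of active indices for which $x_i$ is an odd multiple of $2^{-l}$. Apply Proposition 7 to $(v_i)_{i\in I_l}$ with $\sigma^2=c_02^{-l}$ and $k=k_l$. For $i\in I_l$, replace $x_i$ by $x_i+2^{-l}y_i$, which lies in $[0,1]$, and declare $i$ inactive if $|y_i|<1$. The remaining active coordinates are multiples of $2^{-(l-1)}$. This step changes $\sum x_iv_i$ by an element of $2C_0c_0^{-1/2}2^{-l/2}D$.

At the end all active coordinates belong to $\{0,1\}$. Since $D$ is convex and contains the origin,

$$\sum_{i=1}^m(x_i-a_i)v_i\in5C_0c_0^{-1/2}D .$$

By Lemma 5, the number of inactive indices is at most

$$12C_0^2\sum_{l\ge1}k_l\le36C_0^2\log\frac1{\mu(K)},$$

and it is zero if $\mu(K)\ge1/2$.

Both conclusions are closed conditions on $(a,x)$ and do not involve $N$. The case of a general $a$ follows by compactness. □

REMARK. The count is optimal. Take $\mu=\gamma_k$, $K=\eta B_\infty^k$, $v_i=e_i$ and $a_i=1/2$, with $\eta=1/(4C)$. Then all $k$ coordinates of $x$ must be fractional, while $\log(1/\gamma_k(K))$ is of order $k$.

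REMARK. When $\mu(K)\ge2/3$ one may replace $K-b$ by $K$, with no symmetry assumption. Indeed, an isotropic log-concave real variable has density at most one, and is nonpositive with probability at most $1-1/e$ by Grünbaum's inequality. So every half-space containing $K$ contains $\frac1{30}B_2^n$. Since $|b|\le\mu(K)^{-1/2}\le2$, we get $K-b\subset61K$.

3.3. *An application: hyperplane sections and the volume bound.* We first recall the proof of the classical estimate [3, 19]

$$\beta(U,K)\ge\frac{\Delta(U)}{\mathrm{vol}(K)^{1/n}}. \tag{6}$$

Let $u_1,\dots,u_n\in U$ be linearly independent, and write $\beta=\beta(U,K)$. Round the coefficients of a point $\sum a_iu_i$ digit by digit, as above. Step $l$ costs an element of $2^{-l}\beta K$, so the translates of $\beta K$ by the lattice $\sum\mathbb Zu_i$ cover $\mathbb R^n$. Thus $\beta^n\mathrm{vol}(K)\ge|\det(u_1,\dots,u_n)|$, which is (6).

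PROOF OF THEOREM 2. The left inequality is (6). Let $X$ be uniform on $K$, with covariance $\Sigma$. Theorem 4 gives

$$\beta(\Sigma^{1/2}B_2^n,K)\le C_0. \tag{7}$$

Let $A$ be the maximum appearing in the statement. By Brunn's theorem, the density of $\langle X,\theta\rangle$ is at most $A$ for every unit vector $\theta$. A real variable with density at most $A$ has variance at least $1/(12A^2)$. Hence $B_2^n\subset\sqrt{12}A\,\Sigma^{1/2}B_2^n$, and (7) yields $\beta(B_2^n,K)\le\sqrt{12}\,C_0A$.

Comparing the entropy of $X$ with that of a Gaussian vector of covariance $\Sigma$, we also have

$$\mathrm{vol}(K)^{1/n}\le\sqrt{2\pi e}\,(\det\Sigma)^{1/(2n)}. \tag{8}$$

When $\Sigma$ is scalar, (7) and (8) prove the last assertion. □

PROOF OF COROLLARY 1. The lower bound follows from (6), as $\Delta$ is invariant under $SL_n$. For the upper bound we may assume that the ellipsoid of minimal volume containing $U$ is $rB_2^n$. The Dvoretzky–Rogers lemma provides $u_1,\dots,u_n\in U$ with $|\det(u_1,\dots,u_n)|\ge r^n(n!/n^n)^{1/2}$. Hence $r\le\sqrt e\,\Delta(U)$.

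Take $T=(\det\Sigma)^{-1/(2n)}\Sigma^{1/2}$, with $\Sigma$ as above. By (7) and (8),

$$\beta(TU,K)\le\frac{C_0\,r}{(\det\Sigma)^{1/(2n)}}\le e\sqrt{2\pi}\,C_0\,\frac{\Delta(U)}{\mathrm{vol}(K)^{1/n}}. \qquad\square$$

3.4. *An application: slabs and $\ell_p$-balls.* The partial coloring lemma of Lovett and Meka [20] rounds a fixed proportion of the coordinates of a point, subject to slab constraints. Theorem 1 reduces the number of fractional coordinates to a constant times the total Gaussian weight of the constraints.

COROLLARY 8. *Let $\theta_1,\dots,\theta_N\in S^{n-1}$ and $\lambda_1,\dots,\lambda_N\ge1$. For every $a\in[0,1]^n$ there is $x\in[0,1]^n$ such that $|\langle\theta_j,x-a\rangle|\le C\lambda_j$ for all $j$, and at most $C\sum_je^{-\lambda_j^2/2}$ coordinates of $x$ are not integers.*

PROOF. Let $K$ be the intersection of the slabs $\{|\langle\theta_j,\cdot\rangle|\le\lambda_j\}$. By Šidák's lemma,

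$$\gamma_n(K)\ge\prod_j(1-e^{-\lambda_j^2/2})\ge\exp\Big(-2\sum_je^{-\lambda_j^2/2}\Big).$$

Apply Theorem 1 with $\mu=\gamma_n$ and $v_i=e_i$. □

REMARK. Let $v_1,\dots,v_m\in B_2^n$ span a subspace $E$ of dimension $d$. Apply Theorem 4 with $X$ uniform on $\sqrt3B_\infty^n$. The random sum $V=\sum\varepsilon_iv_i$ satisfies $\|V\|_\infty\le\sqrt3C_0$ and $\mathbb E|V|^2=\mathbb E|P_EV|^2\le C_0^2d$. By Hölder's inequality, one choice of signs gives

$$\Big\|\sum_{i=1}^m\varepsilon_iv_i\Big\|_p\le\sqrt3\,C_0\,d^{1/p}\qquad\text{for all }2\le p\le\infty .$$

So neither of the factors $\sqrt{\log d}$ and $\sqrt p$ in the estimates of [6] is needed. This special case requires only a product density, and is already within reach of the methods of [16, 17].

**REFERENCES**

[1] Balasubramanian, K. and Kasiviswanathan, S. (2026). A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.

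[2] Ball, K. (1986). Cube slicing in $\mathbb R^n$. *Proc. Amer. Math. Soc.* **97** 465–473.

[3] Banaszczyk, W. (1993). Balancing vectors and convex bodies. *Studia Math.* **106** 93–100.

[4] Banaszczyk, W. (1998). Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Structures Algorithms* **12** 351–360.

[5] Bansal, N. and Jiang, H. (2026). Decoupling via affine spectral-independence: Beck–Fiala and Komlós bounds beyond Banaszczyk. *Proc. STOC 2026*. arXiv:2508.03961.

[6] Barthe, F., Guédon, O., Mendelson, S. and Naor, A. (2005). A probabilistic approach to the geometry of the $\ell_p^n$-ball. *Ann. Probab.* **33** 480–513.

[7] Bhaskara, A., Mahabadi, S. and Vakilian, A. (2023). Tight bounds for volumetric spanners and applications. *Proc. NeurIPS 2023*.

[8] Bizeul, P., Klartag, B. and Lehec, J. (2026). Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.

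[9] Bobkov, S. G., Chistyakov, G. P. and Götze, F. (2014). Fisher information and the central limit theorem. *Probab. Theory Related Fields* **159** 1–59.

[10] Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. *J. Funct. Anal.* **22** 366–389.

[11] Courtade, T. A., Fathi, M. and Pananjady, A. (2019). Existence of Stein kernels under a spectral gap, and discrepancy bounds. *Ann. Inst. H. Poincaré Probab. Statist.* **55** 777–790.

[12] Dadush, D., Garg, S., Lovett, S. and Nikolov, A. (2019). Towards a constructive version of Banaszczyk's vector balancing theorem. *Theory Comput.* **15**.

[13] Dadush, D., Nikolov, A., Talwar, K. and Tomczak-Jaegermann, N. (2018). Balancing vectors in any norm. *Proc. FOCS 2018*.

[14] Giannopoulos, A. (1997). On some vector balancing problems. *Studia Math.* **122** 225–234.

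[15] Gluskin, E. D. (1989). Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces. *Math. USSR-Sb.* **64** 85–96.

[16] Guo, S., Fang, E. X. and Lu, J. (2026). Vector balancing via directional total variation. arXiv:2609.11189.

[17] Karingula, S. R. and Lovett, S. (2026). An elementary proof of the Komlós conjecture. arXiv:2609.20979.

[18] Klartag, B. and Lehec, J. (2025). Affirmative resolution of Bourgain's slicing problem using Guan's bound. *Geom. Funct. Anal.* **35**.

[19] Lovász, L., Spencer, J. and Vesztergombi, K. (1986). Discrepancy of set-systems and matrices. *European J. Combin.* **7** 151–160.

[20] Lovett, S. and Meka, R. (2015). Constructive discrepancy minimization by walking on the edges. *SIAM J. Comput.* **44** 1573–1582.

[21] Naor, A. (2024). *Extension, Separation and Isomorphic Reverse Isoperimetry.* Mem. Eur. Math. Soc. **11**.

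[22] Reis, V. and Rothvoss, T. (2023). Vector balancing in Lebesgue spaces. *Random Structures Algorithms* **62** 667–688.

[23] Rothvoss, T. (2017). Constructive discrepancy minimization for convex sets. *SIAM J. Comput.* **46** 224–234.

[24] Smirnov, G. and Vershynin, R. (2026). Discrepancy and Fisher information. Preprint.

[25] Song and Zhang (2026). An $O(1)$ bound for the KLS constant. arXiv:2610.01447v2.
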